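\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{problem}{Problem}
\newtheorem*{convention}{Convention}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\db}{\bar\partial}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\vol}{\operatorname{vol}}

\title{Zero in the spectrum of K\"ahler manifolds\\ without a group action}
\author{Claude}
\date{Autonomous unpublished manuscript}

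\begin{document}
\maketitle

\begin{abstract}
We prove that zero lies in the spectrum of the Hodge Laplacian of every complete K\"ahler manifold whose Ricci curvature is bounded below. More precisely, for some $p$ there are compactly supported $(p,0)$-forms that are arbitrarily close to being holomorphic. This answers the zero-in-the-spectrum question for K\"ahler manifolds of bounded geometry. It was known for normal covers of compact K\"ahler manifolds, and the Riemannian analogue is false. The proof combines a weighted estimate for the $\db$-equation, whose loss is subexponential in the size of the weight, with a mean value inequality for Monge--Amp\`ere extremal functions. As a second application we bound the first eigenvalue of a compact K\"ahler manifold without holomorphic forms in terms of its volume, with the optimal exponent.
\end{abstract}

\section{Introduction}

On a closed manifold the kernel of the Laplacian on differential forms is the cohomology, and it is never trivial. On a non-compact manifold the harmonic forms may disappear, and one looks for their remnants at the bottom of the spectrum. This paper shows that such remnants exist on all K\"ahler manifolds with uniform local geometry. We first recall the question and its history.

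\subsection*{The zero-in-the-spectrum question}

Let $X$ be a complete Riemannian manifold and $\Delta$ its Hodge Laplacian, acting on square-integrable forms of all degrees. Does zero belong to the spectrum of $\Delta$? The question grew out of Gromov's work on large manifolds \cite{Gro86} and was posed in this generality by Lott \cite{Lot96}. The answer is positive for Euclidean space, because of slowly varying functions. It is positive for the hyperbolic plane for a different reason: there is a spectral gap on functions, but there are square-integrable harmonic $1$-forms. It is in fact positive for every complete surface \cite{Lot96}. In higher dimensions it fails, even under the strongest uniformity assumptions.

\begin{thm}[Farber--Weinberger, \cite{FW01}]
In every dimension at least six there is a closed manifold on whose universal cover the Hodge Laplacian is invertible.
\end{thm}

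Further examples were given by Higson, Roe and Schick \cite{HRS01}. A positive answer therefore requires additional structure.

\subsection*{The K\"ahler case}

A K\"ahler metric is a natural candidate for such a structure. Donnelly and Fefferman found infinitely many harmonic $L^2$-forms for the Bergman metric of a strongly pseudoconvex domain \cite{DF83}. Gromov found them on universal covers of compact K\"ahler hyperbolic manifolds \cite{Gro91}, and Chen treated non-compact K\"ahler hyperbolic manifolds \cite{Che06}. In all these results the K\"ahler form has a bounded primitive. That hypothesis was recently removed in the presence of a cocompact group, in the course of the proof of Campana's abelianity conjecture.

\begin{thm}[OpenAI, {\cite[Section 3]{OAI26}}]\label{ThmCovers}
On an infinite normal cover of a compact K\"ahler manifold or orbifold, zero belongs to the spectrum of the Laplacian on $(p,0)$-forms for some $p$.
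\end{thm}

The deck group $P$ of the cover $U$ is an essential part of that proof. One works on $(U\times U)/P$, where the diagonal is compact, and obtains a contradiction from its cohomology class after pushing down to a compact manifold. This leaves open whether the phenomenon is due to K\"ahler geometry alone, or whether it also needs symmetry.

\subsection*{Results of this paper}

We show that no symmetry is needed.

\begin{thm}\label{ThmMain}
Let $X$ be a complete K\"ahler manifold of complex dimension $n$. Assume that its Ricci curvature is bounded below or, more generally, that it has bounded local size in the sense of Definition \ref{DefSize}. Then zero belongs to the spectrum of the Laplacian on $(p,0)$-forms for some $p\in\{0,\dots,n\}$. Equivalently, for some $p$,
$$
\inf\left\{ \frac{\|\db\alpha\|}{\|\alpha\|} \;\middle|\; \alpha\neq0 \text{ a smooth compactly supported $(p,0)$-form}\right\}=0 \; .
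$$
\end{thm}

Bounded local size asks only for bounds on the volume and the packing number of balls of one fixed radius. It involves neither curvature nor injectivity radius. The degree $p$ cannot be prescribed: on the product of $k$ hyperbolic planes with $\CC P^{n-k}$ the conclusion holds for $p=k$ only.

\begin{cor}\label{CorMain}
Zero belongs to the spectrum of the Hodge Laplacian of
\begin{itemize}
\item[(i)] every cover of a compact K\"ahler manifold, normal or not,
\item[(ii)] every leaf of a non-singular holomorphic foliation of a compact K\"ahler manifold,
\item[(iii)] every Riemannian manifold of bounded geometry whose metric is bi-Lipschitz equivalent to a K\"ahler metric.
\end{itemize}
\end{cor}

By (iii), the Farber--Weinberger manifolds cannot be made K\"ahler by any bi-Lipschitz change of the metric, equivariant or not.

Our argument is quantitative, and it also applies to compact manifolds. Hersch proved that the first eigenvalue of any metric on the two-sphere is at most $8\pi$ divided by the area \cite{Her70}. Bourguignon, Li and Yau extended this to projective manifolds, with a constant depending on a map to projective space \cite{BLY94}. Under a local hypothesis, and allowing forms of all types $(p,0)$, we obtain a bound that is independent of the complex structure and the K\"ahler class.

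\begin{thm}\label{ThmCompact}
Let $X$ be a compact K\"ahler manifold of complex dimension $n$ with no non-zero holomorphic forms of positive degree. Assume that $\operatorname{Ric}\geq-1$ and that all balls of radius $\frac12$ have volume at least $\nu>0$. Let $\lambda$ be the smallest positive eigenvalue of the Laplacian on $(p,0)$-forms, $0\le p\le n$. Then
$$
\min\{\lambda,1\}\;\leq\; C\,\vol(X)^{-1/n}\exp\Big(C\sqrt{\log(2+\vol(X))}\Big) \; ,
$$
where $C$ depends only on $n$ and $\nu$.
\end{thm}

Large multiples of the Fubini--Study metric show that the exponent $1/n$ is optimal. We do not know whether the local hypotheses can be dropped from Theorems \ref{ThmMain} and \ref{ThmCompact}.

\subsection*{The method and its sources}

Suppose that the $L^2$-Dolbeault complex of $X$ is exact. By solving $n$ rounds of $\db$-equations we write each member of a partition of unity as $\chi_i=\sum_jV_{ji}$, with $V_{ji}=-V_{ij}$. If a finite set $I$ contains all indices near a fixed ball $K$, then
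\begin{equation}\label{EqFlux}
1=\sum_{i\in I,\ j\notin I}V_{ji}\qquad\text{on } K \; .
\end{equation}
We make the right-hand side small by solving the equations with weights that are $1$ on the support of the data and about $e^{t/2}$ on $K$. Two facts make this possible. The first is that such a weight costs only a factor $e^{\sqrt t}$ in the $\db$-estimate, provided it is close enough to being plurisubharmonic (Theorem \ref{ThmWeighted}). The second is that suitable weights exist for all but $e^{C\sqrt t}$ of the indices (Proposition \ref{PropCount}). The right-hand side of \eqref{EqFlux} is then of size $e^{C\sqrt t-t/4}$, which is absurd for large $t$. The second fact is our substitute for a group action.

The general plan of improving solutions by weights built from negative potentials, while keeping volumes under control, is taken from \cite{OAI26}. Weights whose gradient is dominated by their complex Hessian go back to Donnelly and Fefferman \cite{DF83}. Multiplying a minimal solution by an exponential of the weight is a device of Berndtsson and Charpentier \cite{BC00}. The decomposition of the $\chi_i$ is Weil's zig-zag \cite{Wei52} applied to Whitney's forms \cite{Whi57}. Our mean value inequality is a higher-dimensional relative of the one defining quadrature domains \cite{Sak82}.

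\subsection*{Outline}

Section 2 fixes the geometric setting and recalls the facts we use. Section 3 studies the extremal functions from which the weights are built. Section 4, which is independent of Section 3, contains the weighted estimate. The results above are proved in Section 5, and Section 6 lists two problems.

\section{Manifolds of bounded local size}

In this section we introduce our geometric hypothesis and the cover attached to it. We then review the $L^2$-Dolbeault complex and the calculus of bounded quasi-plurisubharmonic functions.

\begin{convention}
Throughout, $(X,\omega)$ is a connected complete K\"ahler manifold of complex dimension $n\geq1$. Norms of forms are taken with respect to the measure $\omega^n$, and $|E|:=\int_E\omega^n$. We normalize $d^c$ so that $dd^c=i\partial\db$.
\end{convention}

\subsection{The cover}

\begin{definition}\label{DefSize}
A complete Riemannian manifold has \emph{bounded local size} if there are $r>0$ and $N\geq1$ such that every ball of radius $4r$ has volume at most $N$ and contains at most $N$ points at mutual distances $\geq r$.
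\end{definition}

\begin{example}\label{ExSize}
By the Bishop--Gromov inequality, a lower bound on the Ricci curvature implies bounded local size with $r=1$, where $N$ depends only on the bound and the dimension. It is also sufficient that balls of radius $5$ have volume bounded above and balls of radius $\frac12$ have volume bounded away from zero.
\end{example}

From now on $X$ has bounded local size. After rescaling we may assume $r=1$, and after increasing $N$ that $|B|\le N$ for all balls $B$ of radius $4$. Fix a maximal set $\{x_i\}$ of points at mutual distances $\geq1$, and put
$$
U_i:=B(x_i,2)\; ,\qquad U_i':=B(x_i,3) \; .
$$
The balls $B(x_i,1)$ cover $X$. Each $U_i$ meets at most $N$ of the $U_j$, and each point lies in at most $N$ of the $U'_j$. Following a minimizing geodesic, we can join $x_i$ to any $x_j$ within distance $R$ by at most $R+1$ jumps of length less than $3$ between points of our set. Hence
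\begin{equation}\label{EqGrowth}
\#\{j \mid d(x_i,x_j)\leq R\}\leq N^{R+1} \; .
\end{equation}
In particular, the bounds of Definition \ref{DefSize} hold for balls of any fixed radius. It follows that bounded local size is preserved by bi-Lipschitz changes of the metric.

Lipschitz functions can be uniformly approximated by smooth ones with almost the same Lipschitz constant \cite{GW79}. This provides:
\begin{itemize}
\item a smooth partition of unity $\{\chi_i\}$ with $\supp\chi_i\subseteq U_i$ and $|d\chi_i|\leq C(N)$,
\item a smooth function $\rho$ with $|\rho-d(x_0,\cdot)|\leq1$ and $|d\rho|\leq2$,
\item smooth compactly supported functions $\zeta_m\colon X\to[0,1]$ with $\sup|d\zeta_m|\to0$, such that $\zeta_m=1$ on any given compact set for large $m$.
\end{itemize}

\subsection{The $L^2$-Dolbeault complex}

Let $\db$ act with its maximal domain on square-integrable $(0,q)$-forms, and write $Z$ for its kernel in any degree. We use the following standard facts, see \cite[Chapters VI--VIII]{Dem}. The Laplacian is essentially self-adjoint on smooth compactly supported forms, and $\Delta=2(\db\db^*+\db^*\db)$. It commutes with conjugation, so it has the same spectrum on $(q,0)$-forms and on $(0,q)$-forms. Let $\sigma(0)$ be the largest constant such that
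$$
\|\db\alpha\|\geq\sigma(0)\cdot\dist(\alpha,Z)
$$
for all $q$ and all $(0,q)$-forms $\alpha\in\dom(\db)$. If $\Delta$ is invertible on $(0,q)$-forms for every $q$, then the complex is exact in all degrees and $\sigma(0)>0$. If $X$ is compact, then $2\sigma(0)^2$ is the number $\lambda$ of Theorem \ref{ThmCompact}.

\subsection{Quasi-plurisubharmonic functions}

A function $w$ is \emph{$\omega$-psh} if $w+\vartheta$ is plurisubharmonic whenever $\vartheta$ is a local potential of $\omega$. We write $\omega_w:=\omega+dd^cw$. Call $f$ \emph{admissible} if it has the form $f(x)=F(x,w_1(x),\dots,w_l(x))$, with $F$ real and smooth and the $w_j$ bounded and $\omega$-psh. Locally, such an $f$ is a difference of bounded plurisubharmonic functions.

Let $v$ be bounded and $\omega$-psh. The theory of Bedford and Taylor \cite{BT82,BT87} defines positive measures and closed positive currents
$$
\mu_k:=\omega_v^k\wedge\omega^{n-k}\quad(0\le k\le n)\; ,\qquad S_k:=\omega_v^k\wedge\omega^{n-k-1}\quad(0\le k<n) \; .
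$$
Thus $\mu_k=\omega\wedge S_k$ and $\mu_{k+1}-\mu_k=dd^cv\wedge S_k$. For admissible $f,g$ it also defines the Radon measures $dd^cf\wedge S_k$ and
$$
\Gamma(f,g):=df\wedge d^cg\wedge S_k\; ,\qquad \Gamma(f):=\Gamma(f,f) \; .
$$
The function $v$ and the index $k$ will be clear from the context. The form $\Gamma$ is symmetric and positive semidefinite, so it satisfies the Cauchy--Schwarz inequality. It obeys the product and chain rules, and
\begin{equation}\label{EqParts}
\int f\,dd^cg\wedge S_k=-\int\Gamma(f,g)\qquad\text{if $f$ has compact support.}
\end{equation}
These statements are local. They follow from the smooth case by continuity of the Bedford--Taylor products along decreasing sequences. For smooth $\chi$ we have $\Gamma(\chi)\leq|d\chi|^2\mu_k$.

We need two further results.

\begin{thm}[\cite{Dem92}, {\cite[Theorem 2]{BK07}}]\label{ThmReg}
Let $v$ be a bounded $\omega$-psh function on $X$, and let $\Omega\Subset X$ be open. On $\Omega$, the function $v$ is the decreasing limit of smooth functions $v_k$ with $dd^cv_k\geq-(1+\varepsilon_k)\omega$, where $\varepsilon_k\to0$.
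\end{thm}

\begin{thm}[{\cite[Theorem 4.4.5]{Hor90}}]\label{ThmHormander}
There is a constant $C(n)$ such that $\int_{|z|<1/2}e^{-\psi}\leq C(n)$ for every plurisubharmonic function $\psi$ on the unit ball of $\CC^n$ with $\psi(0)=0$ and $\psi<1$.
\end{thm}

\section{Extremal functions}

To each $U_i$ we attach the largest non-positive $\omega$-psh function that has a prescribed depth $L$ on $U_i$. We show that its integral is polynomial in $L$, although the volume of $X$ may grow exponentially. We then reverse the roles of the two variables, and show that only polynomially many of these functions are deep on a given ball. In this section $C$ denotes constants that depend only on $n$ and $N$, unless stated otherwise.

\subsection{Local estimates}

We begin with a version of the Chern--Levine--Nirenberg inequality \cite{CLN69}. It uses only first derivatives of the cut-off functions, which is why no curvature bound is needed.

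\begin{lemma}\label{LemCaccioppoli}
Let $w$ be $\omega$-psh with $-L\leq w\leq0$, where $L>0$. Let $g$ be admissible with compact support. Then, for every bounded $\omega$-psh function $v$ and every $k<n$,
\begin{align}
\int g^2\,\Gamma(w)&\leq 2L\int g^2\mu_k+4L^2\int\Gamma(g) \; ,\label{EqCacc}\\
\int g^2\,\omega_w\wedge S_k&\leq3\int g^2\mu_k+5L\int\Gamma(g) \; .\label{EqCLN}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{EqParts} and Cauchy--Schwarz,
\begin{align*}
0\leq\int g^2(w+L)\,\omega_w\wedge S_k&=\int g^2(w+L)\mu_k-\int g^2\Gamma(w)-2\int g(w+L)\Gamma(g,w)\\
&\leq L\int g^2\mu_k-\frac12\int g^2\Gamma(w)+2L^2\int\Gamma(g) \; .
\end{align*}
This is \eqref{EqCacc}. The left-hand side of \eqref{EqCLN} equals $\int g^2\mu_k-2\int g\,\Gamma(g,w)$. It is therefore at most $\int g^2\mu_k+L\int\Gamma(g)+L^{-1}\int g^2\Gamma(w)$, and we insert \eqref{EqCacc}.
\end{proof}

\begin{lemma}\label{LemLocal}
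Let $v$ be $\omega$-psh with $-L\leq v\leq0$, where $L\geq1$. Let $u\leq0$ be bounded and $\omega$-psh. Then, for all $i$ and all $k\le n$,
$$
\int_{\overline{U_i}}(1-u)^{1/2}\mu_k\leq CL^k\int_{U_i'}(1-u)^{1/2}\omega^n \; .
$$
In particular $\mu_k(\overline{U_i})\leq CL^k$.
\end{lemma}

\begin{proof}
Put $a:=1-u$, so that $a\geq1$ and $dd^ca\leq\omega$. Let $k<n$, let $\chi$ be smooth with compact support, and set $Y:=\int\chi^2a^{-3/2}\Gamma(a)$. Then
\begin{align*}
0\leq\int\chi^2a^{-1/2}(\omega-dd^ca)\wedge S_k&=\int\chi^2a^{-1/2}\mu_k-\frac Y2+2\int\chi a^{-1/2}\Gamma(\chi,a)\\
&\leq\int\chi^2\mu_k-\frac Y4+4\int a^{1/2}\Gamma(\chi) \; .
\end{align*}
For $g:=\chi a^{1/4}$ this gives
$$
\int\Gamma(g)\leq2\int a^{1/2}\Gamma(\chi)+\frac Y8\leq4\int a^{1/2}\Gamma(\chi)+\frac12\int\chi^2\mu_k \; .
$$
Applying \eqref{EqCLN} with $w=v$ we obtain
$$
\int\chi^2a^{1/2}\mu_{k+1}\leq20L\int(\chi^2+|d\chi|^2)\,a^{1/2}\mu_k \; .
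$$
Now iterate, using cut-off functions with $|d\chi|\le 2n$ between the balls $B(x_i,2+j/n)$, $j=0,\dots,n$. The last claim is the case $u=0$.
\end{proof}

\subsection{The mass of an extremal function}

\begin{definition}
Let $A\Subset X$ be open and $L\geq1$. The \emph{extremal function of $A$ of depth $L$} is
$$
v_{A,L}:=\sup\{w \mid w \text{ is $\omega$-psh on $X$},\ w\leq0,\ w\leq-L\text{ on }A\} \; .
$$
\end{definition}

Since $A$ is open, the upper semicontinuous regularization of this supremum belongs to the defining family. So does the constant $-L$. Hence $v_{A,L}$ is $\omega$-psh, takes values in $[-L,0]$, and equals $-L$ on $A$. Clearly
\begin{equation}\label{EqMonotone}
A'\subseteq A\quad\Longrightarrow\quad v_{A,L}\leq v_{A',L} \; .
\end{equation}

\begin{lemma}\label{LemBalayage}
For $v=v_{A,L}$ the measure $|v|\mu_n$ is supported in $\overline A$.
\end{lemma}

\begin{proof}
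This is the usual balayage argument. Around any point of the open set $\{v<0\}\setminus\overline A$ choose a coordinate ball $B$ with $\overline B\cap\overline A=\emptyset$, and a potential $\vartheta$ of $\omega$ near $\overline B$, such that $\sup_{\overline B}v+\osc_{\overline B}\vartheta<0$. By \cite[Proposition 9.1]{BT82} there is a plurisubharmonic function $w\geq v+\vartheta$ near $\overline B$ that agrees with $v+\vartheta$ outside $B$ and satisfies $(dd^cw)^n=0$ on $B$. By the maximum principle $w-\vartheta\leq0$. Hence $w-\vartheta$, extended by $v$, belongs to the defining family, and so it equals $v$. Thus $\mu_n=0$ on $B$.
\end{proof}

On a compact manifold, Stokes' theorem would now bound the volume of $\{v<0\}$ by $\mu_n(\overline A)$. In our situation we have to exclude that mass is lost at infinity. We do so by first considering a high power of $v$.

\begin{prop}\label{PropMass}
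Let $A$ be an open subset of some $U_i$, and let $v=v_{A,L}$. For all integers $p\geq1$ and $0\le k\leq n$,
$$
\int_X|v|^p\mu_k\leq CL^{n+p} \; .
$$
Moreover $\int_X\Gamma(v)<\infty$ for every $k<n$.
\end{prop}

\begin{proof}
For $k=n$ the bound follows from Lemmas \ref{LemBalayage} and \ref{LemLocal}. Let $k<n$ and let $\chi$ be smooth with compact support. Since $|v|=-v$, formula \eqref{EqParts} gives
\begin{equation}\label{EqPower}
\int\chi^2|v|^p(\mu_k-\mu_{k+1})=-p\int\chi^2|v|^{p-1}\Gamma(v)+2\int\chi|v|^p\,\Gamma(\chi,v) \; .
\end{equation}
By Cauchy--Schwarz,
\begin{equation}\label{EqStep}
\int\chi^2|v|^p\mu_k\leq\int\chi^2|v|^p\mu_{k+1}+\frac1p\int|v|^{p+1}|d\chi|^2\mu_k \; .
\end{equation}
Put $\Lambda:=1+\log N$ and $\xi_R:=(1+e^{\Lambda(\rho-R)})^{-1}$. Then $|d\xi_R|\leq2\Lambda\xi_R$. By \eqref{EqGrowth} and Lemma \ref{LemLocal}, the function $\xi_R^2$ is integrable for each of $\mu_0,\dots,\mu_n$. Applying \eqref{EqStep} to $\zeta_m\xi_R$ and letting $m\to\infty$, we see that it holds for $\chi=\xi_R$. If $p\geq8\Lambda^2L$, its last term is at most half of its left-hand side. For such $p$ we conclude that
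$$
\int\xi_R^2|v|^p\mu_k\leq2^{n-k}\int|v|^p\mu_n \; .
$$
Letting $R\to\infty$ shows that $\int|v|^p\mu_k$ is finite for all $k$ and all large $p$.

Now suppose that $\int|v|^{p+1}\mu_k<\infty$ for all $k$, where $p\geq1$. If we take $\chi=\zeta_m$ in \eqref{EqStep}, the last term tends to zero. Hence
$$
\int|v|^p\mu_0\leq\int|v|^p\mu_1\leq\dots\leq\int|v|^p\mu_n\leq CL^{n+p} \; .
$$
The first claim follows by descending induction on $p$. Finally, \eqref{EqPower} with $p=1$ and Cauchy--Schwarz give
$$
\frac12\int\zeta_m^2\Gamma(v)\leq\int|v|\mu_{k+1}+2\int v^2|d\zeta_m|^2\mu_k \; ,
$$
which is bounded in $m$.
\end{proof}

\subsection{A mean value inequality}

The next proposition says that an almost plurisuperharmonic function cannot be much larger on the set $\{v_{A,L}<0\}$, on average, than it is on $\overline A$.

\begin{prop}\label{PropMean}
Let $A$ be an open subset of some $U_i$, and let $v=v_{A,L}$. Let $G\geq0$ be a bounded function such that $-G$ is $\omega$-psh. Then
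$$
\int_XG\,|v|\,\omega^n\leq L\int_{\overline A}G\,\mu_n+CL^{n+2} \; .
$$
The constant does not depend on $G$.
\end{prop}

\begin{proof}
Let $k<n$ and $\zeta=\zeta_m$. We have $|v|(\mu_k-\mu_{k+1})=v\,dd^cv\wedge S_k$, so that
$$
\int\zeta^2G|v|(\mu_k-\mu_{k+1})=-\int\zeta^2G\,\Gamma(v)-\int\zeta^2v\,\Gamma(G,v)-2\int\zeta Gv\,\Gamma(\zeta,v) \; .
$$
On the other hand,
$$
0\leq\frac12\int\zeta^2v^2(\omega-dd^cG)\wedge S_k=\frac12\int\zeta^2v^2\mu_k+\int\zeta^2v\,\Gamma(v,G)+\int\zeta v^2\,\Gamma(\zeta,G) \; .
$$
We add these relations and discard the non-positive term containing $\Gamma(v)$. By Cauchy--Schwarz,
$$
\int\zeta^2G|v|(\mu_k-\mu_{k+1})\leq\frac12\int v^2\mu_k+E_m\cdot\Big(\int v^2|d\zeta|^2\mu_k\Big)^{1/2} \; ,
$$
where
$$
E_m:=2\sup G\cdot\Big(\int\Gamma(v)\Big)^{1/2}+\Big(\int\zeta^2v^2\,\Gamma(G)\Big)^{1/2} \; .
$$
By Proposition \ref{PropMass}, the integrals $\int(\zeta v)^2\mu_k$ and $\int\Gamma(\zeta v)$ are bounded in $m$. Hence \eqref{EqCacc}, applied to $w=-G$ and $g=\zeta v$, shows that $E_m$ is bounded in $m$. The factor multiplying $E_m$ tends to zero. In the limit we obtain
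$$
\int G|v|\mu_k\leq\int G|v|\mu_{k+1}+CL^{n+2} \; .
$$
Sum over $k$ and use Lemma \ref{LemBalayage}.
\end{proof}

Fix holomorphic coordinates $z$ on an open subset of $U_0$ whose range contains $\{|z|\leq2\}$, and put $K:=\{|z|<\frac14\}$. We come to the main result of this section.

\begin{prop}\label{PropCount}
There are constants $\gamma>0$ and $C_K$, depending on $X$ and the chart, with the following property. For every $L\geq1$ there is a set $I$ of indices such that
\begin{itemize}
\item[(i)] $\#I\leq C_KL^{2(n+1)(n+2)}$,
\item[(ii)] $I$ contains all $i$ with $U_i\cap K\neq\emptyset$,
\item[(iii)] $\int_K\exp(-\gamma\, v_{U_j,L})\,\omega^n\leq C_K$ for all $j\notin I$.
\end{itemize}
\end{prop}

\begin{proof}
Call $i$ \emph{bad} if $v_{U_i,L}\leq-1$ everywhere on $K$. Let $I$ consist of the bad indices and the at most $N$ indices required by (ii).

Ad (i): Let $u:=v_{K,M}$, where $M\geq1$ will be chosen in a moment, and let $G:=(1-u)^{1/2}$. The function $s\mapsto-(1-s)^{1/2}$ is convex on $s\leq0$, with derivative in $(0,\frac12]$. Hence $-G$ is $\omega$-psh. Moreover $G\geq\sqrt M$ on $K$, and $G\leq1+|u|$ everywhere. If $i$ is bad, then Proposition \ref{PropMean} and Lemma \ref{LemLocal}, applied to $v=v_{U_i,L}$, give
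$$
\sqrt M\,|K|\leq\int_XG|v|\,\omega^n\leq CL^{n+1}\int_{U_i'}G\,\omega^n+CL^{n+2}\leq C_1L^{n+2}\Big(1+\int_{U_i'}|u|\,\omega^n\Big) \; .
$$
We may assume $C_1\geq N\geq|K|$, and we choose $\sqrt M:=2C_1L^{n+2}/|K|$. Then $\int_{U_i'}|u|\,\omega^n\geq1$ for every bad $i$. By Proposition \ref{PropMass}, the number of bad indices is at most $N\int_X|u|\,\omega^n\leq CM^{n+1}$.

Ad (iii): Let $j\notin I$ and $v=v_{U_j,L}$. There is $y\in K$ with $v(y)>-1$. Let $\vartheta$ be a bounded potential of $\omega$ on $\{|z|<2\}$, and put $\gamma:=(2+\osc\vartheta)^{-1}$. The plurisubharmonic function
$$
\psi:=\gamma\big(v+\vartheta-v(y)-\vartheta(y)\big)
$$
vanishes at $y$, and it satisfies $\psi<1$ and $-\gamma v\leq1-\psi$. Since $K$ lies in the coordinate ball of radius $\frac12$ around $y$, the claim follows from Theorem \ref{ThmHormander}.
\end{proof}

\section{The weighted estimate}

In this section we study how the constant $\sigma(0)$ changes when a weight is introduced. Only completeness and the K\"ahler condition are used here.

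Let $v$ be an $\omega$-psh function with $-L\leq v\leq0$, and put
\begin{equation}\label{EqWeight}
\varphi:=\frac12\Big(1+\frac vL\Big)^2\; ,\qquad\|\alpha\|_t^2:=\int_X|\alpha|^2e^{t\varphi}\,\omega^n\qquad(t\geq0) \; .
\end{equation}
Since $0\leq\varphi\leq\frac12$, these norms are all equivalent. In particular $\dom(\db)$ and $Z$ do not depend on $t$. Let $\sigma(t)$ be the largest constant such that $\|\db\alpha\|_t\geq\sigma(t)\dist_t(\alpha,Z)$ for all $q$ and all $(0,q)$-forms $\alpha\in\dom(\db)$. A direct comparison of norms gives $\sigma(t)\geq e^{-t/4}\sigma(0)$. This would lose everything that the weight gains. For large $L$ much more is true.

\begin{thm}\label{ThmWeighted}
For all $t\geq0$,
$$
\sigma(t)\geq e^{-\sqrt t}\,\sigma(0)-t\sqrt{n/L} \; .
$$
\end{thm}

We first prove a lemma. It moves a minimal solution from one weight to a nearby one.

\begin{lemma}\label{LemShift}
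Let $0<h\leq t$. Let $\alpha\in\dom(\db)$ be a $(0,q)$-form that is orthogonal to $Z$ with respect to $\|\cdot\|_t$, with $\|\alpha\|_t=1$ and $\|\db\alpha\|_t=s$. Then $\beta:=e^{h\varphi/2}\alpha$ lies in $\dom(\db)$, and
$$
\|\db\beta\|_{t-h}\leq\Big(1+\frac h{2\sqrt t}\Big)s+h\sqrt{n/L} \; .
$$
\end{lemma}

\begin{proof}
Fix $\zeta=\zeta_m$, put $\eta:=\sup|d\zeta|$, and choose an open set $\Omega\Subset X$ containing $\supp\zeta$.

We begin by regularizing the weight on $\Omega$. Apply Theorem \ref{ThmReg} on a neighborhood of $\overline\Omega$. The resulting functions satisfy $v_k\geq-L$, and $\limsup_k\sup_\Omega v_k\leq0$ by Dini's argument. Dividing $1+v_k/L$ by constants that are at least $1$ and tend to $1$, we obtain for large $k$ smooth functions $f_k\colon\Omega\to[0,1]$ with $dd^cf_k\geq-2\omega/L$. They converge pointwise to $1+v/L$. Put $\varphi_k:=f_k^2/2$ on $\Omega$ and $\varphi_k:=\varphi$ elsewhere. On $\Omega$,
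\begin{equation}\label{EqSelf}
dd^c\varphi_k=i\partial f_k\wedge\db f_k+f_k\,dd^cf_k\geq i\partial\varphi_k\wedge\db\varphi_k-\frac2L\,\omega \; .
\end{equation}
Write $\|\cdot\|_{(k)}$ for the norm with weight $e^{t\varphi_k}$. Let $\alpha_k$ be the element of $\alpha+Z$ that minimizes this norm. The difference $\alpha-\alpha_k$ lies in $Z$. It is thus orthogonal to $\alpha_k$ for the weight $e^{t\varphi_k}$, and to $\alpha$ for the weight $e^{t\varphi}$. Hence
$$
\|\alpha-\alpha_k\|^2\leq\|\alpha-\alpha_k\|_{(k)}^2=\int\langle\alpha-\alpha_k,\alpha\rangle\,(e^{t\varphi_k}-e^{t\varphi})\,\omega^n \; .
$$
By Cauchy--Schwarz and dominated convergence, $\alpha_k\to\alpha$ in $L^2$.

Next we use the Bochner--Kodaira--Nakano inequality \cite[Chapter VII]{Dem}. Let $\theta$ be a real $(1,1)$-form with eigenvalues $\theta_j$, and write a $(0,q)$-form $\xi$ in a unitary frame that diagonalizes $\theta$. Put
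$$
Q_\theta(\xi):=\sum_{\#J=q}\ \sum_{j\notin J}\theta_j\,|\xi_J|^2 \; .
$$
This expression is linear in $\theta$, and non-negative if $\theta\geq0$. It equals $(n-q)|\xi|^2$ for $\theta=\omega$, and $|\db f\wedge\xi|^2$ for $\theta=i\partial f\wedge\db f$. The trivial line bundle with metric $e^{t\varphi_k}$ has curvature $-t\,dd^c\varphi_k$. Thus, for smooth $\xi$ with compact support in $\Omega$, the inequality and \eqref{EqSelf} give
\begin{equation}\label{EqBKN}
\|\db\xi\|_{(k)}^2+\|\db_{(k)}^*\xi\|_{(k)}^2\geq t\int Q_{dd^c\varphi_k}(\xi)\,e^{t\varphi_k}\omega^n\geq t\,\|\db\varphi_k\wedge\xi\|_{(k)}^2-\frac{2nt}L\|\xi\|_{(k)}^2 \; .
\end{equation}
We have $\db\alpha_k=\db\alpha$, and by minimality $\db^*_{(k)}\alpha_k=0$ on $\Omega$ in the sense of distributions. By Friedrichs' lemma, \eqref{EqBKN} therefore applies to $\xi=\zeta\alpha_k$. As $k\to\infty$, the upper limit of its left-hand side is at most $(s+\eta)^2+\eta^2$. Consequently
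$$
\limsup_{k\to\infty}\|\zeta\,\db\varphi_k\wedge\alpha_k\|_{(k)}\leq\frac{s+2\eta}{\sqrt t}+\sqrt{2n/L} \; .
$$

Now consider $\beta_k:=\zeta e^{h\varphi_k/2}\alpha_k$, which converges to $\zeta\beta$ in $L^2$. We have
$$
e^{(t-h)\varphi_k/2}\,\db\beta_k=e^{t\varphi_k/2}\Big(\zeta\,\db\alpha+\db\zeta\wedge\alpha_k+\frac h2\,\zeta\,\db\varphi_k\wedge\alpha_k\Big) \; .
$$
Thus $\db\beta_k$ is bounded in $L^2$, and so it converges weakly to $\db(\zeta\beta)$. The left-hand side then converges weakly to $e^{(t-h)\varphi/2}\db(\zeta\beta)$. It follows that
$$
\|\db(\zeta\beta)\|_{t-h}\leq s+\eta+\frac h2\Big(\frac{s+2\eta}{\sqrt t}+\sqrt{2n/L}\Big) \; .
$$
Finally let $m\to\infty$. Then $\eta\to0$ and $\zeta_m\beta\to\beta$, and one more weak limit proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmWeighted}]
Let $\alpha$ and $\beta$ be as in the lemma, with $h\leq1$. We claim that the distance of $\beta$ from $Z$ is $1$ up to an error of second order in $h$. Let $\mathbb E$ denote the integral with respect to the probability measure $|\alpha|^2e^{t\varphi}\omega^n$, and put $Y:=e^{h\varphi/2}$. For every $\xi\in Z$,
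$$
\mathbb E(Y)=\langle\beta-\xi,\alpha\rangle_t\leq\|\beta-\xi\|_{t-h}\,\|\alpha\|_{t+h}=\|\beta-\xi\|_{t-h}\,\mathbb E(Y^2)^{1/2} \; .
$$
Since $1\leq Y\leq1+h$, the variance of $Y$ is at most $h^2$, and so $\mathbb E(Y^2)\leq(1+h^2)\,\mathbb E(Y)^2$. Hence $\dist_{t-h}(\beta,Z)\geq(1+h^2)^{-1/2}$, as claimed.

The infimum of $s$ over all such $\alpha$ is $\sigma(t)$. The lemma therefore yields
$$
\sigma(t-h)\leq(1+h^2)^{1/2}\Big(\Big(1+\frac h{2\sqrt t}\Big)\sigma(t)+h\sqrt{n/L}\Big) \; .
$$
Fix $t>0$ and a large integer $l$, put $h:=t/l$, and apply this at the points $h,2h,\dots,lh$. We have
$$
\prod_{j=1}^l\Big(1+\frac h{2\sqrt{jh}}\Big)\leq\exp\Big(\frac{\sqrt h}2\sum_{j=1}^lj^{-1/2}\Big)\leq e^{\sqrt t} \; .
$$
Thus $\sigma(0)\leq(1+h^2)^{l/2}\,e^{\sqrt t}\big(\sigma(t)+t\sqrt{n/L}\big)$. The first factor tends to $1$ as $l\to\infty$.
\end{proof}

\section{Zero in the spectrum}

We now combine the two preceding sections. First we decompose the partition of unity, assuming that the $\db$-equation is solvable. Both of our theorems then follow by summing the pieces.

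\subsection{Decomposing the partition of unity}

Assume that the $L^2$-Dolbeault complex is exact in the degrees $(0,q)$ with $q\geq1$, and that $\sigma(0)>0$. Put $\sigma_0:=\min\{\sigma(0),1\}$. Given $t\geq1$, define
\begin{equation}\label{EqL}
L:=4n\,t^2e^{2\sqrt t}\,\sigma_0^{-2} \; .
\end{equation}
For a tuple $\tau=(i_0,\dots,i_q)$ of indices let $U_\tau:=U_{i_0}\cap\dots\cap U_{i_q}$. Let $\varphi_\tau$ be the function \eqref{EqWeight} associated with $v_{U_\tau,L}$, and let $\|\cdot\|_\tau$ be the norm with weight $e^{t\varphi_\tau}$. We write $j\tau$ for $(j,i_0,\dots,i_q)$. These norms have three properties.
\begin{itemize}
\item[(a)] If $\alpha$ is supported in $U_\tau$, then $\|\alpha\|_\tau=\|\alpha\|$. Indeed, $\varphi_\tau=0$ on $U_\tau$.
\item[(b)] We have $\|\cdot\|_\tau\leq\|\cdot\|_{j\tau}$, by \eqref{EqMonotone}.
\item[(c)] Every $\db$-closed $L^2$-form $f$ of type $(0,q)$, $q\geq1$, can be written as $f=\db V$ with $\|V\|_\tau\leq\sqrt L\,\|f\|_\tau$. Indeed, Theorem \ref{ThmWeighted} and \eqref{EqL} give $\sigma(t)\geq\frac12\sigma_0e^{-\sqrt t}\geq L^{-1/2}$.
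\end{itemize}

\begin{prop}\label{PropDescent}
There are holomorphic $L^2$-functions $c_i$ and $L^2$-functions $V_{ij}=-V_{ji}$, with $V_{ij}=0$ if $U_i\cap U_j=\emptyset$, such that
$$
\chi_i=c_i+\sum_jV_{ji}\; ,\qquad\|c_i\|_i\leq C_2L^{n/2}\; ,\qquad\|V_{ij}\|_i\leq C_2L^{n/2} \; .
$$
Here $C_2\geq1$ depends only on $n$ and $N$.
\end{prop}

\begin{proof}
We consider families of forms $F_\tau$ that are alternating in $\tau$ and vanish when $U_\tau=\emptyset$. Put $(bF)_\tau:=\sum_jF_{j\tau}$. This sum has at most $N$ non-zero terms. The operator $b$ preserves the class of such families, commutes with $\db$, and satisfies $b^2=0$. For $\tau=(i_0,\dots,i_q)$ define the $(0,q)$-form
$$
W^q_\tau:=q!\sum_{k=0}^q(-1)^k\chi_{i_k}\,\db\chi_{i_0}\wedge\dots\wedge\widehat{\db\chi_{i_k}}\wedge\dots\wedge\db\chi_{i_q} \; .
$$
It is supported in $U_\tau$, so $\|W^q_\tau\|_\tau\leq C$ by (a). We have $W^0_i=\chi_i$ and $W^{n+1}=0$. Since $\sum_j\chi_j=1$ and $\sum_j\db\chi_j=0$,
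$$
\db W^q_\tau=(q+1)!\;\db\chi_{i_0}\wedge\dots\wedge\db\chi_{i_q}=(bW^{q+1})_\tau \; .
$$

By descending induction on $q\geq1$ we construct families $V^q$ of $(0,q-1)$-forms in $\dom(\db)$, indexed by $(q+1)$-tuples, such that
\begin{equation}\label{EqInduction}
W^q=\db V^q+bV^{q+1}\; ,\qquad\|V^q_\tau\|_\tau\leq CL^{(n+1-q)/2} \; .
\end{equation}
We start with $V^{n+1}=V^{n+2}=0$. Let $0\leq q\leq n$, and suppose that \eqref{EqInduction} holds for $q+1$. Put $F^q:=W^q-bV^{q+1}$. Then
$$
\db F^q=b\,(W^{q+1}-\db V^{q+1})=b^2V^{q+2}=0 \; ,
$$
and (b) gives
$$
\|F^q_\tau\|_\tau\leq C+\sum_j\|V^{q+1}_{j\tau}\|_{j\tau}\leq CL^{(n-q)/2} \; .
$$
If $q\geq1$, let $V^q_\tau$ be the solution of $\db V^q_\tau=F^q_\tau$ that minimizes $\|\cdot\|_\tau$. This norm does not depend on the ordering of $\tau$, and the minimal solution depends linearly on the data. Hence $V^q$ is alternating and vanishes when $U_\tau=\emptyset$. The bound in \eqref{EqInduction} follows from (c). For $q=0$ we put $c_i:=F^0_i$ and $V_{ij}:=V^1_{ij}$, and use (b) once more.
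\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Suppose that $\Delta$ is invertible on $(p,0)$-forms for all $p$. Then the $L^2$-Dolbeault complex is exact in all degrees, and $\sigma(0)>0$. Let $t\geq1$, define $L$ by \eqref{EqL}, and apply Proposition \ref{PropDescent}. Exactness in degree zero gives $c_i=0$.

Let $I$ and $\gamma$ be as in Proposition \ref{PropCount}. We sum the identities $\chi_i=\sum_jV_{ji}$ over $i\in I$. The terms with $j\in I$ cancel, which leaves
$$
1=\sum_{i\in I,\ j\notin I}V_{ji}\qquad\text{almost everywhere on }K \; .
$$
This sum has at most $N\cdot\#I$ non-zero terms. Take $t$ so large that $t/L\leq\gamma$. From \eqref{EqWeight} we see that $\varphi_j\geq\frac12+v_{U_j,L}/L$. For $j\notin I$ it follows that
$$
\int_Ke^{-t\varphi_j}\omega^n\leq e^{-t/2}\int_K\exp(-\gamma\, v_{U_j,L})\,\omega^n\leq C_Ke^{-t/2} \; .
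$$
By Cauchy--Schwarz,
$$
\int_K|V_{ji}|\,\omega^n\leq\|V_{ji}\|_j\,\Big(\int_Ke^{-t\varphi_j}\omega^n\Big)^{1/2}\leq C_2\sqrt{C_K}\;L^{n/2}e^{-t/4} \; .
$$
Integrating the sum over $K$, we conclude that
$$
|K|\leq C'\,L^{2(n+1)(n+2)+n/2}\,e^{-t/4} \; ,
$$
with $C'$ independent of $t$. But $\log L=O(\sqrt t)$, so the right-hand side tends to zero as $t\to\infty$. This is a contradiction.

The equivalent formulation holds because $\langle\Delta\alpha,\alpha\rangle=2\|\db\alpha\|^2$ for smooth compactly supported $(p,0)$-forms, and these forms are a core for $\Delta$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorMain}]
The manifolds in (i) and (ii) are complete and K\"ahler, and they have bounded curvature. In (iii) the K\"ahler metric is complete and has bounded local size, so Theorem \ref{ThmMain} applies to it. The Hodge Laplacian of a complete manifold is invertible if and only if the $L^2$-de Rham complex is exact. That complex does not change under a bi-Lipschitz change of the metric.
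\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCompact}]
By Example \ref{ExSize} we may take $r=1$ and $N=N(n)$. Let $m$ be the number of points $x_i$, so that $m\leq\vol(X)/\nu$. By Hodge symmetry the Dolbeault complex is exact in the degrees $(0,q)$ with $q\geq1$. We apply Proposition \ref{PropDescent} with
$$
t:=16\log(2mC_2) \; .
$$
The $c_i$ are constants, and summing over all indices gives $\sum_ic_i=1$.

By Proposition \ref{PropMass}, the set $\{v_{U_i,L}<-L/2\}$ has measure at most $C_3L^n$, with $C_3=C_3(n)$. Outside this set $\varphi_i\geq\frac18$. Suppose that $|X|\geq(C_3+1)L^n$. Then
$$
|c_i|^2e^{t/8}L^n\leq\|c_i\|_i^2\leq C_2^2L^n \; .
$$
This means $|c_i|\leq\frac1{2m}$ for all $i$, contradicting $\sum_ic_i=1$. Therefore $|X|<(C_3+1)L^n$. By \eqref{EqL},
$$
\min\{\lambda/2,1\}=\sigma_0^2\leq C\,t^2e^{2\sqrt t}\,|X|^{-1/n} \; .
$$
Since $t\leq C(n,\nu)\log(2+\vol(X))$, the theorem follows.
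\end{proof}

\section{Outlook}

The weighted estimate holds on every complete K\"ahler manifold. Bounded local size was used to control the partition of unity and the mass of the extremal functions. If the local geometry degenerates quickly at infinity, these quantities can exceed the gain $e^{-t/4}$, and our argument gives no conclusion.

\begin{problem}
Does zero belong to the spectrum of the Hodge Laplacian of every complete K\"ahler manifold, with no assumption on its local geometry?
\end{problem}

The compact counterpart is a scale-invariant form of Theorem \ref{ThmCompact}. For $n=1$ it is Hersch's inequality.

\begin{problem}
Is $\lambda^n\vol(X)$ bounded by a constant depending only on $n$, for all compact K\"ahler manifolds of dimension $n$ without holomorphic forms of positive degree?
\end{problem}

\end{document}
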